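\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title[Heegaard surfaces and triangulations]{Heegaard surfaces and triangulations: an explicit genus bound for non-Haken 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li proved that the irreducible Heegaard splittings of a closed non-Haken 3--manifold are finite in number, and Colding and Gabai gave a computable bound on their genus in the hyperbolic case. We prove that the genus is at most $2^{Ct^2}$, where $t$ is the number of tetrahedra in any triangulation and $C$ is a universal constant. We also construct hyperbolic non-Haken manifolds with irreducible splittings of genus exponential in $t$.
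\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Heegaard splitting $M=V\cup_\Sigma W$ of a closed orientable 3--manifold is strongly irreducible if every compressing disk of $V$ meets every compressing disk of $W$. We call $M$ non-Haken if it is irreducible and has no two-sided incompressible surface of positive genus. By Casson and Gordon \cite{CG}, every irreducible splitting of such a manifold is strongly irreducible.

Li \cite{L1,L2} proved that a non-Haken manifold has finitely many isotopy classes of irreducible splittings. The first paper treats each genus separately, and the second bounds the genus by a compactness argument. Moriah, Schleimer and Sedgwick \cite{MSS} independently treated families of the form $H+nK$. For hyperbolic manifolds, Colding and Gabai \cite{CoG} used minimal surfaces to show that a genus bound can be computed. Their work led to a classification algorithm \cite{CGK} and to a structure theorem in the Haken case \cite{Kal}. To our knowledge, no explicit estimate for the genus has been given. Our main theorem provides one.

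\begin{theorem}\label{main}
There is a universal constant $C$ such that, if a closed orientable non-Haken 3--manifold has a triangulation with $t$ tetrahedra, then each of its irreducible Heegaard splittings has genus at most $2^{Ct^2}$.
\end{theorem}

Nothing is assumed about the geometry of the manifold or the efficiency of the triangulation. Together with \cite{L1}, the theorem recovers the main result of \cite{L2}. It is a special case of the following statement, which also allows incompressible tori.

\begin{theorem}\label{general}
Let $M$ be a closed orientable irreducible 3--manifold with a triangulation with $t$ tetrahedra. If $M$ has a strongly irreducible Heegaard splitting of genus greater than $2^{Ct^2}$, then $M$ contains a closed orientable incompressible surface of genus at least two.
\end{theorem}

The minimal Heegaard genus is at most linear in $t$. For the maximal genus of an irreducible splitting, no subexponential bound is possible.

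\begin{theorem}\label{lower}
There is a constant $c>0$ such that, for every large $t$, some closed hyperbolic non-Haken 3--manifold with a triangulation with at most $t$ tetrahedra has an irreducible Heegaard splitting of genus at least $2^{ct}$. These manifolds have bounded volume.
\end{theorem}

We have not been able to close the gap between the exponents $t$ and $t^2$, and we do not estimate the number of splittings. Theorem~\ref{main} does make the stabilization bound of \cite{L2} explicit.

\begin{corollary}\label{stable}
There is a universal constant $C'$ such that, for a manifold as in Theorem~\ref{main}, any two Heegaard surfaces of the same genus $g\ge 2^{C't^2}$ are isotopic.
\end{corollary}

Here is an outline of the proof. After some compressions, the Heegaard surface becomes a least weight incompressible surface $S$ in the exterior of a link of complexity $O(t)$. Where Li passes to a limit lamination, we use Dirichlet's theorem to approximate $S$ by a large multiple of a normal surface $K$. We then show that $K$ is incompressible in $M$. A short compressing curve of $K$ is excluded by an argument adapted from \cite{MSS}. The main difficulty is a fold, where two parallel sheets of $K$ are joined by a U-turn. To prevent folds, we first split the branched surface carrying $S$ along all the planar pieces of $S$ that lie deep inside it. Splitting away disks and annuli is central in \cite{L2,CoG}. What is new here is that our splitting involves only $O(t)$ parameters, however large the pieces are, and that it reaches every thick fold.

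Section~\ref{Slink} constructs the link and the surface $S$, and section~\ref{Sapprox} constructs $K$. Folds are studied in section~\ref{Sfold}. The upper bound is proved in section~\ref{Smain}, and the examples are in section~\ref{Sexample}.

\section{Heegaard surfaces and link exteriors}\label{Slink}

\begin{notation}
Until the proof of Theorem~\ref{general} is complete, $M$ is as in that theorem, and $M=V\cup_\Sigma W$ is a strongly irreducible splitting of genus $g\ge2$. Thus $M\ne S^3$ by \cite{W}. The constants implied by $O(\cdot)$ are universal. The weight of a surface is the number of points in which it meets the edges.
\end{notation}

We may assume that each edge lies in $O(1)$ tetrahedra. To arrange this, make the triangulation simplicial and subdivide it barycentrically. Only the halves of the old edges can have valence greater than 6, and each tetrahedron contains exactly one of them. The star of such a half-edge is the suspension of a polygon, and we replace it by the suspension of a zigzag triangulation of that polygon. This multiplies $t$ by $O(1)$.

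Let $F$ be a closed two-sided normal or almost normal surface. It cuts each tetrahedron into product pieces, which lie between parallel normal disks, and $O(1)$ other pieces. In $M$ cut along $F$, let $\Gamma(F)$ be a thin regular neighborhood of the other pieces. The closure of the rest is an $I$--bundle $\Psi(F)$, the \emph{parallelity bundle}; compare \cite{Sch}. Its horizontal boundary $\partial_h\Psi(F)$ lies in $F$. Its vertical boundary consists of annuli, which meet each tetrahedron in $O(1)$ squares. The manifold $\Gamma(F)$ has a triangulation with $O(t)$ tetrahedra in which these annuli are subcomplexes and each triangle on $F$ lies in one tetrahedron of $M$.

The next lemma is a relative of Scharlemann's no-nesting lemma \cite{S}. The proof labels a sweepout, as in \cite{RS,BSS}.

\begin{lemma}\label{Lsweep}
Consider loops in $\Sigma$ that are essential in both $V$ and $W$. Two such loops cannot bound disjoint singular disks in $M$, and no such loop lies in a ball.
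\end{lemma}
\begin{proof}
Let $\Sigma_u$, $-1<u<1$, sweep from a spine of $V$ to a spine of $W$, with $\Sigma_0=\Sigma$ and with sides $V_u$ and $W_u$. A meridian of $\Sigma_u$ is an essential simple closed curve bounding a disk in one side, and that side is its type. Disjoint meridians have the same type.

Suppose $N_1$ and $N_2$ are disjoint compact sets whose interiors contain meridians of $\Sigma_u$ for every $u$. Then all meridians of $\Sigma_u$ in $N_1\cup N_2$ have one type, which is locally constant in $u$. For $u$ near $-1$, a small meridian around a point of the spine misses $N_1$ or $N_2$, so the type is $V$. For $u$ near $1$ it is $W$. Hence no such sets exist.

Let $z$ be a loop as in the lemma, and let $N$ be a neighborhood of a singular disk bounded by $z$. We claim that $int(N)$ contains a meridian of every $\Sigma_u$. Say $u\ge0$. After a small push, $z$ is an essential loop in $int(V_u)$. Make the disk transverse to $\Sigma_u$. Some circle in the preimage of $\Sigma_u$ is essential in $\Sigma_u$, and an innermost such circle is null-homotopic in $V_u$ or $W_u$. The loop theorem gives a meridian in any neighborhood of its image. This proves the claim and the first assertion.

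Now suppose $z$ lies in the interior of a ball $N_1$, and let $N_2$ be a disjoint spherical shell around it. Fix $u$ and a sphere in $int(N_2)$ that surrounds $N_1$ and is transverse to $\Sigma_u$. Suppose all the intersection curves are trivial in $\Sigma_u$. Since $N_1$ contains a meridian, the part of $\Sigma_u$ outside the sphere lies in disks. Then $\Sigma_u$ can be isotoped into a ball, and $M=S^3$. So some intersection curve is essential, and an innermost one is a meridian in $N_2$. This contradicts the second paragraph.
\end{proof}

\begin{definition}
Let $S$ be a separating surface in a 3--manifold $M_0$. A loop $z\subset S$ is \emph{flanked} if it is essential in $S$ and each side of $S$ contains a singular annulus from $z$ to a loop in $S$ whose spanning arc is not homotopic into $S$, rel endpoints, within that side.
\end{definition}

\begin{proposition}\label{Plink}
Suppose $g/t$ is sufficiently large. There are a link $L\subset M$ with exterior $M_0$ and a closed connected separating surface $S\subset int(M_0)$ with the following properties.
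\begin{enumerate}
\item $L$ and $M_0$ are subcomplexes of a triangulation of $M$ with $O(t)$ tetrahedra and bounded edge valence.
\item $M_0$ is irreducible and $\partial$--irreducible, and $S$ is incompressible in $M_0$.
\item $\operatorname{genus}(S)\ge2$ and $g=O(t\operatorname{genus}(S))$.
\item Two flanked loops cannot bound disjoint singular disks in $M$, and no flanked loop lies in a ball in $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Rubinstein and Stocking \cite{R,St}, we may assume that $\Sigma$ is almost normal. Let $\Psi_V$ be the part of $\Psi(\Sigma)$ in $V$. The surface $\Sigma-\partial_h\Psi_V$ is made of $O(t)$ cells. So some component $F$ of $\partial_h\Psi_V$ has genus at least 2 and satisfies $g=O(t\operatorname{genus}(F))$.

A simple closed curve in $F$ that is null-homotopic in $V$ cuts off a planar piece of $F$. Indeed, let $Q$ be the base of the adjacent component of $\Psi_V$, and cap off $Q$ and $F$ to get closed surfaces $\hat Q$ and $\hat F$. Collapsing the fibers and crushing the rest of $V$ gives a map $V\to Q/\partial Q$. The group $\pi_1(\hat Q)$ injects into $\pi_1(Q/\partial Q)$, and $\hat F$ covers $\hat Q$. So the curve is trivial in $\hat F$.

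Let $\mathcal C_V$ consist of the boundary curves of $\partial_h\Psi_V$ that are essential in $\Sigma$. Define $\mathcal C_W$ in the same way. Pushing $\mathcal C_V$ into $V$ and $\mathcal C_W$ into $W$ gives a link with $O(1)$ linear segments in each tetrahedron. Every sublink satisfies (1), by a bounded subdivision of each tetrahedron.

If $\Sigma-\mathcal C_V$ is incompressible in $V$ and $\Sigma-\mathcal C_W$ is incompressible in $W$, let $S=\Sigma$ and let $L$ be the whole link. Otherwise, say $\Sigma-\mathcal C_V$ compresses in $V$. Cut $V$ along compressing disks for the complement of $\mathcal C_V$ until none remains. By the previous paragraph, one resulting handlebody $V'$ has genus at least that of $F$. Let $S=\partial V'$, and let $L$ consist of the push-offs of the curves of $\mathcal C_V$ that lie on $S$. These curves are essential in $S$, as a trivial one would allow another compression. The surface $\Sigma$ gives a nontrivial strongly irreducible splitting of $M-int(V')$. By \cite[Theorem 2.1]{CG}, a manifold with such a splitting is irreducible and has incompressible boundary.

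In both cases (3) holds, and each side $Y$ of $S$ in $M$ is irreducible. Moreover $L\cap Y$ is the push-off of a possibly empty multicurve $\mathcal C\subset S$ such that $S-\mathcal C$ is $\pi_1$--injective in both $S$ and $Y$. The manifold $Y\cap M_0$ is obtained by gluing $S\times I$ to a copy of $Y$ along $S-\mathcal C$. So it is irreducible and $S$ is incompressible in it. Hence $M_0$ is irreducible. It is not a solid torus, so (2) follows.

Let $z$ be a flanked loop. In the Bass--Serre tree of this decomposition of $Y\cap M_0$, the element $z$ fixes two different vertices corresponding to $S$. So it fixes an edge at each, and is conjugate in $\pi_1(S)$ into the group of a component of $S-\mathcal C$. Thus $z$ is essential in $Y$. In the second case we move the loops off the disks along which $V$ was cut, by an ambient isotopy preserving $S$. They are then loops in $\Sigma$ that are essential in $V$ and $W$, because $\pi_1(V')$ injects into $\pi_1(V)$ and $W\subset M-int(V')$. Lemma~\ref{Lsweep} gives (4).
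\end{proof}

From now on we use the triangulation in (1), and $t$ denotes its number of tetrahedra. Properties (2)--(4) are preserved by homeomorphisms of the pair $(M,M_0)$. We choose $S$ of least weight among all its images under such homeomorphisms, and we take it to be normal.

We will need two results from normal surface theory. The first is due to Jaco and Oertel \cite{JO}; this form of it is in \cite[Theorem 4.1.36]{Mat}.

\begin{theorem}\label{TJO}
Let $S$ be a closed connected orientable incompressible normal surface of positive genus in a compact orientable irreducible and $\partial$--irreducible 3--manifold. Suppose $S$ has least weight in its isotopy class and $S=K+K'$. Then $K$ is incompressible and has no sphere components.
\end{theorem}

The second is Haken's theorem on fundamental disks, in the relative form found in the proof of \cite[Theorem 4.1.13]{Mat}, combined with \cite[Lemma 6.1]{HLP}.

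\begin{theorem}\label{Tdisk}
Let $\Gamma$ be a compact orientable irreducible 3--manifold with $\tau$ tetrahedra, and let $F\subset\partial\Gamma$ be a simplicial subsurface. If $\partial\Gamma$ has a compressing disk with boundary in $F$, then it has one that consists of $2^{O(\tau)}$ normal disks and has boundary in $F$.
\end{theorem}

\section{Approximation by normal surfaces}\label{Sapprox}

For each type of normal disk that occurs $h>0$ times in $S$, choose a prism $(\text{polygon})\times[0,h]$ in its tetrahedron, containing these disks at heights $\frac12,\frac32,\dots,h-\frac12$. Where two disks of $S$ meet, we let their collars of radius $\frac12$ match. The union $N\subset M_0$ of the prisms is a fibered neighborhood of a branched surface as in \cite{FO}, with its vertical boundary pinched. Its fibers have lengths, and it meets the edges of the triangulation in fibers. A path is \emph{horizontal} if it has locally constant height in each prism.

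The tops and bottoms of the prisms are called \emph{lids}. There are at most $10t$ lids, their union is the frontier of $N$, and each fiber meets $O(1)$ of them. Let $N^\circ$ be $N$ minus the lids. The \emph{depth} of a point of $N$ is its distance along its fiber to the nearest lid. Let $Z_k$ be the set of points of $S$ of depth greater than $k$. It is an open subsurface and a union of open cells of $S$.

For an integer $j$, we can \emph{shift} the points of $Z_{|j|}$ a distance $j$ along the fibers, in the direction of a co-orientation of $S$. This is an embedding into $S$, because the co-orientation of a separating surface alternates along each fiber.

By a \emph{vertical annulus} we mean an embedded annulus $x\times J\subset N^\circ$ in which $J$ is an interval measuring length along the fibers, and the circles $x_a=x\times\{a\}$ are horizontal and essential in $M_0$. Unless stated otherwise, $x_a\subset S$ exactly when $a$ is a half-integer.

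\begin{lemma}\label{Lvertical}
In a vertical annulus, a vertical arc between consecutive curves of $S$ is not homotopic into $S$, rel endpoints, in its side of $M_0$.
\end{lemma}
\begin{proof}
Otherwise the annulus $A$ between these curves is $\partial$--compressible, and so it is parallel to an annulus $A'\subset S$ across a solid torus. If the solid torus contained no lid, it would be an $I$--bundle with horizontal boundary $A'$. Its base would be a M\"obius band, and $A$ would not be longitudinal. So it contains a lid, and $A'$ contains a normal disk. Move $A$ off the edges and replace $A'$ by $A$. This isotopy lowers the weight of $S$, a contradiction.
\end{proof}

\begin{lemma}\label{Lcap}
Let $w\times[a,b]\subset N^\circ$ be an embedded union of vertical arcs that meets $S$ in circles $w_a,w_{a+1},\dots,w_b$ which are null-homotopic in $M_0$. Suppose that on one side of this annulus, the component of $S-\bigcup w_i$ next to each $w_j$ contains an essential curve of $S$. Then on the other side it bounds a product $D^2\times[a,b]\subset M_0$ that meets $S$ in level disks.
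\end{lemma}
\begin{proof}
Each $w_j$ bounds a disk $\Delta_j\subset S$. By the hypothesis, $\Delta_j$ lies on the other side and contains no other $w_i$. The sphere $\Delta_j\cup(w\times[j,j+1])\cup\Delta_{j+1}$ bounds a ball in $M_0$. This ball contains no essential curve of $S$, so its interior misses the connected surface $S-\Delta_j-\Delta_{j+1}$. These balls form the product.
\end{proof}

Let $P\subset N^\circ$ be a co-oriented surface transverse to the fibers. We write $P\times[-r,r]$ for the union of the vertical arcs of radius $r$ centered on $P$. Height in the prisms defines a function $f\colon P\to\mathbb R/\mathbb Z$, which along any path lifts to a real function. The total change of this real function is the \emph{holonomy} of the path, and its maximum minus its minimum is the \emph{drift}. The drift of a closed curve is the largest drift of a path going once around it. A \emph{lift} of a path in $P$ is a horizontal path obtained by moving it along the fibers. The signed distance from a path to a lift varies by exactly the drift, and its values at the two ends differ by the holonomy.

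\begin{lemma}\label{Lapprox}
Let $k\ge1$, let $0<\epsilon<1/100$, and let $X$ be a union of planar components of $Z_k$. There are a number $n$ with $k/\epsilon\le n\le k\epsilon^{-O(t)}$, and a possibly empty two-sided normal surface $K\subset N^\circ-\overline X$ transverse to the fibers, with the following properties.
\begin{enumerate}
\item Let $\sigma$ be a maximal vertical arc in $N^\circ-\overline X$. Its length is within $\epsilon n$ of $n|\sigma\cap K|$. The distance from either end of $\sigma$ to the $i$--th point of $\sigma\cap K$, counted from that end, is within $\epsilon n$ of $(i-\frac12)n$.
\item Every path in a normal disk of $K$ has drift at most $\epsilon n$.
\item $K$ is a normal summand of $S$.
\item $|\chi(S)-n\chi(K)|=O(ktn)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the arcs in (1) \emph{segments}. The disks of $X$ cut the prisms into \emph{blocks}, and the height of a block is the length of a segment. Call a segment or block \emph{critical} if its closure contains a point of depth at most $k$. Note that every point of $\overline X-X$ has depth at most $k$, and that there are $O(kt)$ critical blocks.

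We claim that the segments longer than $2k+2$ have only $O(t)$ different lengths. A critical segment or block that is this long contains a point at vertical distance exactly $k+1$ from a lid. Each cell of a lid accounts for $O(1)$ lengths in this way. A non-critical segment has the height of a block containing it. Across each of its sides, a non-critical block meets exactly one block, which has the same height. Some chain of such blocks reaches a critical block, since $X$ contains no closed surface. This proves the claim.

Let $\epsilon'$ be a small universal multiple of $\epsilon$. Let $\ell_1,\dots,\ell_d$ be the lengths in the claim, let $e=\lceil2/\epsilon'\rceil$, and let $T=2e^d(2k+2)/\epsilon'$. By Dirichlet's theorem, there is a positive integer $q\le e^d$ such that each $q\ell_i/T$ is within $1/e$ of an integer. Put $n=T/2q$. Then $n$ lies in the required range and $\epsilon'n\ge2k+2$. So the length of every segment is within $\epsilon'n$ of $vn$ for an even integer $v\ge0$.

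On each segment that lies in an edge, mark $v$ points at distances $(i-\frac12)n$ from one end. A vertical edge of a block is cut into segments only at points of depth at most $k$, and these lie in $O(1)$ intervals of length $2k$. So if the block has height close to $vn$, each of its vertical edges has exactly $v$ marks, and the $i$--th is within $O(\epsilon'n)$ of height $(i-\frac12)n$. The same holds for each rectangle of segments in a face. Join corresponding marks by arcs in the faces, and span these by disks in the blocks, keeping the heights within $O(\epsilon'n)$. The result is a normal surface $K$ satisfying (1) and (2). Since each $v$ is even, $K$ bounds an $I$--bundle and is two-sided. Each prism contains at most as many disks of $K$ as of $S$, which gives (3).

Give a normal disk with $s$ sides the curvature $1-s/2+\sum1/(\text{valence})$, summed over the edges at its corners. The Euler characteristic of a closed normal surface is its total curvature. So
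\[
\chi(S)-n\chi(K)=\sum_{\text{blocks}}(\text{curvature})(\text{height}-vn).
\]
The critical blocks contribute $O(ktn)$. The others, glued along common sides, form $I$--bundles with $O(kt)$ free sides in all. On each connected bundle the factor $\text{height}-vn$ is constant. The interior of each horizontal boundary component embeds in $X$, so it is planar. Its Euler characteristic, and hence its total curvature, is therefore bounded in absolute value by a constant times its number of free sides. This gives (4).
\end{proof}

By (1), $K\times[-0.49n,0.49n]$ is embedded in $N^\circ-\overline X$. By (3) and Theorem~\ref{TJO}, each component of $K$ has positive genus and is $\pi_1$--injective in $M_0$. After a small perturbation, $f$ is a Morse function on $K$.

\begin{lemma}\label{Ldrift}
No component of $K$ lies in a ball in $M$. No compressing disk for $K$ in $M$ has boundary of drift at most $n/100$.
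\end{lemma}
\begin{proof}
Let $z\subset K$ be an essential simple closed curve with zero holonomy and drift at most $n/4$. It is isotopic to a lift in $S$, which is flanked by Lemma~\ref{Lvertical}. So $z$ does not lie in a ball. Each component of $K$ contains an essential level curve of $f$, and the first assertion follows.

Let $\gamma$ have drift at most $n/100$ and bound a compressing disk. By the above, its holonomy is nonzero. So a regular level set of $f$ has nonzero algebraic intersection with $\gamma$, and it contains an arc running from one side of $\gamma$ to the other with interior disjoint from $\gamma$. Close this arc along $\gamma$ to get a curve $\eta$ crossing $\gamma$ once. The boundary of a thin neighborhood of $\gamma\cup\eta$ has zero holonomy and drift less than $n/4$. As in \cite{MSS}, it bounds a band sum of two copies of the disk. So it is trivial in $K$, and $\gamma$ lies on a torus.

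Choose a regular level curve $x$ on this torus that misses the edges and has nonzero algebraic intersection with $\gamma$. Some arc of $\gamma-x$ runs from one side of $x$ to the other. Close it along $x$ to get a curve $\eta'$ crossing $x$ once. Since $x$ and $\eta'$ generate the homology of the torus, the holonomy of $\eta'$ is an integer $\pm d$ with $0<d\le n/100$.

Number the lifts of $x$ in $S$ consecutively as $x^j$, with $x^0$ next to $x$. A thin neighborhood of $x\cup\eta'$, cut along $x$, is a pair of pants. Its lifts are bounded by $x^j$, $x^{j+d}$ and a curve that is null-homotopic in $M_0$. By Lemma~\ref{Lcap}, for $|j|\le3d$ these lifts extend to parallel annuli $A_j\subset S$ from $x^j$ to $x^{j+d}$. So in the region filled by these annuli and the products between them, $S$ is the product of a circle with $d$ parallel spirals.

Let $T_j$ be the torus formed by $A_j$ and the vertical annulus between $x^j$ and $x^{j+d}$. A Dehn twist along $T_0$ removes one turn from each spiral. It replaces $A_1,\dots,A_d$ by annuli close to the vertical annulus over $x$, which have weight zero. The torus $T_1$ carries $x$ and $\eta'$, so it is $\pi_1$--injective in $M_0$. It therefore meets the 1--skeleton, whose complement has free fundamental group. Thus $A_1$ has positive weight, and the twist lowers the weight of $S$. This contradicts the choice of $S$.
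\end{proof}

\section{Folds}\label{Sfold}

In this section we show that, where many sheets of $S$ make a U-turn together, the middle sheets lie in planar components of $Z_k$. The number $k$ does not depend on how far these sheets extend.

\begin{definition}
Let $r\ge1000$ be a half-integer. A vertical annulus $A=x\times[-r,r]$ is a \emph{fold} of radius $r$ if there is a solid torus $U\subset M$, identified with the product of a half-disk of radius $r$ and $x$, such that
\begin{enumerate}
\item $A$ is the product of the diameter and $x$;
\item the part of $U$ at radius at least $r/2$ lies in $M_0$, and meets $S$ exactly in the annuli of half-integer radius.
\end{enumerate}
The annulus of radius $a$ joins $x_a$ to $x_{-a}$. We say that $U$ lies \emph{behind} $A$, and we call the other side of $A$ the \emph{front}.
\end{definition}

The next proof uses two half-disks joined by a vertical band. This is the pinched disk of \cite{L2}.

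\begin{lemma}\label{Larc}
Suppose $P\times[-r,r]$ is embedded in $N^\circ$, and $x\subset P$ is a horizontal curve such that $A=x\times[-r,r]$ is a fold. Let $\alpha\subset P$ be an embedded arc of drift at most $r/100$ with $\alpha\cap x=\partial\alpha$. Then $\alpha$ has zero holonomy. If both ends of $\alpha$ are in front, then one of the two curves formed by $\alpha$ and an arc of $x$ is null-homotopic in $M_0$.
\end{lemma}
\begin{proof}
Suppose $\alpha$ starts behind $A$. Its lift starting on $x_j$, for a half-integer $j$ near $3r/4$, stays in the annulus of radius $j$. As the drift is small, it ends on $x_j$, and the holonomy is zero.

So assume that both ends are in front. Let $Q$ be a thin neighborhood of $x\cup\alpha$ on the front side. It is a pair of pants. Every point of $S$ in $Q\times[-0.9r,0.9r]$ is joined in $S-\partial A$ to some $x_a$ with $|a|<r$. So this product misses $\partial U-A$, and it meets $U$ only in $A$.

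Let $b$ be an arc of $x$ with $\partial b=\partial\alpha$, and let $y=\alpha\cup b$. Let $R_h\subset U$ be the product of $b$ and the semicircle of radius $h$. For $r/2\le a<a'\le0.9r$, put
\[
C[a,a']=D_a\cup\bigcup_{a\le h\le a'}\bigl(R_h\cup(\alpha\times\{-h,h\})\bigr),
\]
where the disk $D_a$ consists of $\alpha\times[-a,a]$ and the two half-disks of radius $a$ over $\partial b$. The fundamental group of this complex is infinite cyclic, and both $y\times\{a\}$ and $y\times\{-a\}$ represent one generator $y$. We claim that if $a'-a=r/10$, the complex contains a flanked loop $z$ that is null-homotopic in it.

Orient $\alpha$ so that its lift $\alpha_h$ starting on $x_h$ ends on $x_{h+s}$, with $s\ge0$. Let $j$ be a half-integer near the middle of $[a,a']$. Suppose first that $s>0$. The arc $\alpha_j$ joins $R_j$ to $R_{j+s}$, and $\alpha_{-j-s}$ joins $R_{j+s}$ to $R_j$. With paths in these rectangles they form a loop $q_j\subset S$ representing $y^2$. Let $z=q_{j+s}q_j^{-1}$, based in $R_{j+s}$. It is null-homotopic in $C[a,a']$. It crosses the core of the annulus of radius $j+2s$ once, so it is essential in $S$.

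Suppose instead that $s=0$ and that both curves in the statement are essential. The lifts of $Q$ at $x_j$ and $x_{-j}$, with the annulus of radius $j$, form a four-holed sphere in $S$ with essential boundary. Let $z$ be $\alpha_j\alpha_{-j}^{-1}$, closed up in $R_j$. It is null-homotopic in $C[a,a']$. It separates two of the holes from the other two, so it is essential in $S$.

In either case, varying $j$ continuously to $j\pm1$ gives singular annuli in $M_0$ on both sides of $S$. Each has a spanning arc that is a vertical arc of $A$. So $z$ is flanked by Lemma~\ref{Lvertical}, as claimed.

Take $C[0.6r,0.7r]$ for $\alpha$. Take also $C[0.8r,0.9r]$ for a parallel copy of $\alpha$, pushed off so that its arc of $x$ contains $b$ in its interior. These two complexes are disjoint, contradicting Proposition~\ref{Plink}(4). So neither case occurs.
\end{proof}

Let $A$ be a vertical annulus. A \emph{monogon} for $A$ is an embedded disk $E\subset M$, transverse to $S$ and $L$, whose boundary consists of a vertical arc $\nu=E\cap A$ and an arc in $S$. Its interior may meet $S$.

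\begin{lemma}\label{Lsubfold}
Let $m\ge1$ and $r_0\ge1000$ be integers, and put $R=2^{40t}(r_0+m)$. Suppose $E$ is a monogon for $A$ with $|E\cap L|\le m$, and $\nu$ has length at least $R$. Then for some $r\in[r_0,R]$, after translating the height coordinate, $x\times[-r,r]\subset A$ is a fold. Moreover, $\nu$ crosses $x\times[-3r,3r]$, and the solid torus extends, with the same product structure, to a solid torus $U$ of radius $3r$ with $U\cap A=x\times[-3r,3r]$. The link $L$ meets $U$.
\end{lemma}
\begin{proof}
We may assume that $E-M_0$ consists of at most $m$ disks, which we call punctures. By surgery along innermost disks of $S$, we may also assume that no circle of $E\cap S$ is trivial in $S$. Then every such circle surrounds a puncture. Call the arcs of $E\cap S$ \emph{chords}. By Lemma~\ref{Lvertical}, the disk between a chord and $\nu$ contains a puncture. So the chords fall into at most $2m$ families that are parallel in $E\cap M_0$.

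Consider a chord from $x_i$ to $x_j$ that is neither first nor last in its family. Let $z\subset S$ be the band sum of $x_i$ and $x_j$ along it. This curve bounds an embedded disk in $M$, made of two copies of a subdisk of $E$ and a rectangle in $A$. The two neighboring chords give annuli from $z$ to $S$ on both sides. So if $z$ were essential it would be flanked, contrary to Proposition~\ref{Plink}(4). Hence $x_i$ and $x_j$ bound an annulus in $S$ spanned by the chord. Call any chord with this property \emph{annular}. At most $4m$ chords are not annular.

The interior of the annulus of an annular chord misses $A$, since the curves of $A\cap S$ are essential and miss the interior of the chord. For the same reason it contains no circle of $E\cap S$. With $x\times[i,j]$ it therefore forms a torus, which a subdisk of $E$ compresses. This torus does not lie in a ball, as $x$ is isotopic to a flanked loop. So it bounds a solid torus with that subdisk as a meridian disk.

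Cut this solid torus along $S$, and consider the piece next to the annulus. If the piece contains no lid, it is an $I$--bundle in $N^\circ$. It is not twisted, since $x$ is a longitude. Its other side is then the annulus of the next chord inward, and we place the two chords in the same \emph{run}. Different annuli give different pieces, so the annular chords form at most $10t$ runs.

Let $w_1\le w_2\le\cdots$ be the sizes of the runs. Put $\theta_0=r_0+4m$ and $\theta_i=\theta_{i-1}+w_i$. There are at least $R/2>11^{10t}\theta_0$ chords, so there is a first $i$ with $w_i\ge10\theta_{i-1}$. Put $\theta=\theta_{i-1}$, so that $\theta\le11^{10t}\theta_0$. Among the runs of size at least $10\theta$, choose an innermost one. It encloses at most $\theta$ other chords. Measured from its center, this run therefore occupies all the radii from $\theta+\frac12$ to $10\theta-\frac12$. Take $r=2\theta+\frac32$.
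\end{proof}

Call a curve in $N$ \emph{short} if it consists of at most $c_0t$ arcs, each lying in one prism. Here $c_0$ is a universal constant, chosen so that the boundary curves of $\partial_h\Psi(K)$ are short for every $K$ given by Lemma~\ref{Lapprox}.

\begin{proposition}\label{Ptail}
For every integer $m\ge1$ there is a number $k\le(2^tm)^{O(t)}$ with the following property. Let $A$ be a vertical annulus with short horizontal circles, and let $E$ be a monogon for $A$ with $|E\cap L|\le m$. Suppose $\nu$ has length at least $k$, and $A$ extends more than $k$ beyond each end of $\nu$. Then $A$ meets a planar component of $Z_k$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{Lapprox} with $X=\emptyset$, with $1$ in place of $k$, and with $\epsilon=2^{-C_1t}/m$. We get a surface $K$ and a number $n$. Let $\delta=C_2t\epsilon n$, where $C_2$ is a large universal constant, and let $r_0=\lceil1000\delta\rceil$. If $C_1$ is large enough, the number $R$ in Lemma~\ref{Lsubfold} is at most $n/20$. Put $k=\lceil2n\rceil$.

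Lemma~\ref{Lsubfold} gives a fold of radius $r$, with $1000\delta\le r\le n/20$, and a solid torus $U$ of radius $3r$. The curves $x_j\subset S$ with $|j|\le3r$ lie in $Z_k$. Let $\Phi$ be any compact connected subsurface of $Z_k$ containing $x_{1/2}$. It suffices to show that $\Phi$ is planar.

\medskip
\noindent\textbf{Step 1.} \emph{A foliation by surfaces parallel to $K$.}

The points of $N$ in the non-product pieces for $K$ have depth less than $n$. So we may take $\Gamma(K)$ so thin that it misses $\Phi$. The fibers of $\Psi=\Psi(K)$ have length within $2\epsilon n$ of $n$. Choose a possibly one-sided surface $P_0\subset\Psi$ that meets each fiber once, within $\delta/10$ of its midpoint. The boundary curves of $P_0$ are short. So we may arrange that they have drift at most $\delta$, and that those with zero holonomy are horizontal. We call the vertical boundary annuli through the remaining curves \emph{spiral annuli}.

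Let $\Psi'$ consist of the points of $\Psi$ within vertical distance $\lambda$ of $P_0$, where $\lambda$ is close to $n/4$ or to $n/5$. Choose a bicollar of $K$, with vertical fibers and radius within $2\delta$ of $n/2-\lambda$, whose boundary contains $\partial_h\Psi'$. Let $N'$ be the union of this bicollar and $\Psi'$. Then $\Phi\subset int(N')$, and every point of $N'$ has depth greater than $n/6$. Foliate the bicollar by copies of $K$, and foliate $\Psi'$ by the surfaces at constant vertical distance from $P_0$. A \emph{level set} is a component of the intersection of $S$ with a leaf.

The curve $x_{1/2}$ is short, so it stays within $\delta$ of a leaf. It projects injectively to the nearby sheets of $K$ and $P_0$, because $A$ is embedded and extends more than $n$ above and below it. Choose $\lambda$ so that this leaf is at least $n/100$ from $\partial_h\Psi'$. By moving $P_0$, or the leaves of the bicollar, by about $\delta$ near the projection of the curve, we make $x_{1/2}$ a regular level set.

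After a generic perturbation, $S$ has finitely many tangencies with the leaves. They are centers and saddles, and no two lie on the same leaf. None lies on the boundary of the bicollar, or on a leaf whose distance $u$ from $P_0$ satisfies $2u\in\mathbb Z$. Also, $S$ contains no boundary curve of $\partial_h\Psi'$.

Suppose a level set in $\Psi'$ contains two points on one fiber of $\Psi'$. They are exchanged by the reflection in $P_0$, and their distance $2u$ is an integer. Vertical translation by $2u$ preserves $S$, so the whole level set is invariant under the reflection. It is regular and the reflection acts freely on it, so it is a circle. Call this circle \emph{exceptional} if $2u\le2r+2$. For every level set that is not exceptional, the vertical arcs of radius $r+1$ about its points are disjoint.

\medskip
\noindent\textbf{Step 2.} \emph{There is an annulus $B\subset S$ in front of $x_{1/2}$ whose other boundary curve either lies in $\partial N'$, or is a curve $x_j$ with $|j|<3r$ that also has $B$ in front of it.}

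Call a regular level circle \emph{folded} if it is the curve at height $\frac12$ of a fold of radius $r$. Starting from $x_{1/2}$, move forward through regular level circles. As long as they are not exceptional, their vertical annuli move by an isotopy. This extends to an ambient isotopy of $M_0$ preserving $S$, so the circles remain folded. They are essential, so they cannot shrink to a center. There are four ways for the motion to stop.

\emph{The circles approach a level set that meets a spiral annulus.} Let $x'$ be one of the circles, very near this level set. Let $y$ be the curve in the leaf of $x'$ that lies in, or vertically over, the spiral annulus. It has nonzero holonomy and drift at most $2\delta$. If $y$ meets $x'$, make them transverse. Then some arc of $y-x'$ has nonzero holonomy. If $y$ misses $x'$, join $x'$ to $y$ by an arc that follows the level set and so has very small drift. Going along this arc, around $y$, and back gives an embedded arc from $x'$ to $x'$ with nonzero holonomy.

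Both possibilities contradict Lemma~\ref{Larc}, applied to the following surface $P$ translated vertically by $\frac12$. In the bicollar, $P$ is the leaf. In $\Psi'$, the curves $x'$ and $y$ are disjoint and we may assume that $x'$ projects injectively to $P_0$. We choose the joining arc so that the union of the three projects injectively, and $P$ is a neighborhood of this union in the leaf. So this case does not occur.

\emph{The circles approach a figure eight.} A thin neighborhood of the figure eight in $S$ is a pair of pants whose vertical neighborhood of radius $r+1$ is embedded. By Lemma~\ref{Larc}, one of its other two boundary curves is trivial. Lemma~\ref{Lcap} fills the annulus over this curve with a product of disks. Sliding the fold across the resulting product shows that the third boundary curve is folded, with its front facing away from the pants. We continue from that curve. The region swept so far, together with the disks bounded by the trivial curves, is a growing annulus in $S$. It is embedded, since $S$ is not a torus. So this case occurs only finitely often.

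\emph{The circles reach $\partial N'$.} Then the swept annulus is $B$.

\emph{The circles reach an exceptional circle $x'$.} The reflection acts on the leaf as the deck transformation of the orientation cover of a component of $P_0$. It acts freely on $x'$, so it exchanges the two sides of $x'$. Thus one of the shifts by $\pm2u$ takes $x'$ to itself and exchanges its sides in $S$. The swept annulus, with its disks removed, lies in $N'$, so this shift is defined on it. The image is a planar surface on the other side of $x'$. It is bounded by $x'$, by trivial curves, and by $x_j$ with $j=\frac12\pm2u$, and it lies in front of $x_j$. Capping off the trivial curves and adding the swept annulus gives $B$.

\medskip
\noindent\textbf{Step 3.} \emph{For $|j|<3r$, the component $\Phi_j$ of $Z_k\cap U$ containing $x_j$ is planar and contains no other $x_i$.}

Shift $\Phi_j$ so that $x_j$ goes to $x_{3r}$. Since $A$ extends more than $6r$ beyond $U$, only points of $\Phi_j\cap A$ can be sent to $x_{\pm3r}$. So the image lies in the annulus of radius $3r$, and $\Phi_j$ is planar.

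Suppose that $\beta\subset\Phi_j$ is a path from $x_j$ to $x_i$, with $i\ne j$, whose interior misses $A$. For $|a|\le3r$, let $\beta_a$ be its vertical translate starting on $x_a$. These paths lie in $U\cap M_0$, and $\beta_{\pm3r}$ lie in the annulus of radius $3r$. So the final height of $\beta_a$ cannot be $a+i-j$, and it must be $-a$. The paths $\beta_a$ then form a singular disk in $U\cap M_0$ whose boundary crosses $x_0$ twice in the same direction on $\partial U$. Hence $\partial U$ compresses in $U\cap M_0$. Since $M_0$ is irreducible and $x$ is essential in it, $U\subset M_0$. But $L$ meets $U$, a contradiction.

\medskip
By Steps 2 and 3, $\Phi$ lies in $\Phi_{1/2}\cup B$ or in $\Phi_{1/2}\cup B\cup\Phi_j$. Each of these is an annulus with planar surfaces attached along single circles, so it is planar.
\end{proof}

\section{Proof of the main theorem}\label{Smain}

Let $m=2^{C_3t}$ and $\epsilon=2^{-C_3t}$, where $C_3$ is a large universal integer. Let $k$ be given by Proposition~\ref{Ptail}, and let $X$ be the union of all planar components of $Z_k$. Apply Lemma~\ref{Lapprox} to $k$, $\epsilon$ and $X$. In this section $K$ and $n$ denote the result. Both $k$ and $n$ are $2^{O(t^2)}$.

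\begin{proposition}\label{Pincomp}
$K$ is incompressible in $M$.
\end{proposition}
\begin{proof}
Let $Y=\Gamma(K)\cup\Psi(K)$ be $M$ cut along $K$. By Lemma~\ref{Ldrift}, no component of $K$ lies in a ball, so $Y$ is irreducible. The boundary curves of $\partial_h\Psi(K)$ have drift $O(t\epsilon n)$. By Lemma~\ref{Ldrift} and Dehn's lemma, each of them is either trivial in $K$ or essential in $Y$.

Call a component of $\Psi(K)$ \emph{flat} if it meets $X$. All points of $\Psi(K)$ have depth greater than $k$. So $X\cap\Psi(K)$ is open and closed in $S\cap\Psi(K)$. It misses $K$, and hence meets every fiber of a flat component. Send each point of the horizontal boundary of a flat component to the nearest point of $X$ on its fiber. This embeds each horizontal boundary component in $X$, so that component is planar. The distance moved is within $\epsilon n$ of $n/2$. So every path in that component, however long, has drift at most $2\epsilon n$.

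Call a component of $\Psi(K)$ \emph{small} if its horizontal boundary is planar and all its boundary curves are trivial in $K$. Since $K$ has no sphere components, each horizontal boundary component of a small component lies in a disk bounded by one of its own boundary curves.

Add all flat and small components to $\Gamma(K)$. Suppose that an annulus in the vertical boundary of a remaining component has trivial boundary curves. The component is not small, so these curves bound disjoint disks on the side away from it. The annulus and the disks bound a ball in $Y$, which we transfer to the $I$--bundle as a copy of $D^2\times I$. We now have $Y=\Gamma^+\cup\Psi^+$, where $\Psi^+$ is an $I$--bundle whose vertical boundary is incompressible in $Y$. So $\Gamma^+$ is irreducible, and $F=\Gamma^+\cap\partial Y$ has essential boundary in $\partial Y$.

The bases of the added bundles are spheres or projective planes with holes, and their boundaries have $O(t)$ edges in all. Therefore $\Gamma^+$ has a triangulation with $O(t)$ tetrahedra in which $F$ and $L\cap\Gamma^+$ are subcomplexes. This bound does not depend on $k$ or $\epsilon$. Each triangle of $F$ lies in a normal disk of $K$, in a flat component, or in a small component.

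Consider a simple closed curve or a properly embedded arc in $F$ that consists of $\ell$ arcs, each in one triangle. Push it out of the maximal disks bounded by boundary curves of small components, so that it runs along the boundaries of these disks. It then has drift $O(\ell t\epsilon n)$. If $F$ were compressible in $\Gamma^+$, Theorem~\ref{Tdisk} would give a compressing curve with $\ell=2^{O(t)}$. For large $C_3$ this contradicts Lemma~\ref{Ldrift}. So $F$ is incompressible in $\Gamma^+$.

Suppose $\partial Y$ has a compressing disk, and choose one that meets the vertical boundary of $\Psi^+$ minimally. It lies in neither $\Gamma^+$ nor $\Psi^+$. An outermost arc gives a $\partial$--compression of some annulus $c$ of this vertical boundary. The $\partial$--compression lies in $\Gamma^+$, since the fibers of an $I$--bundle are essential. Surgery on $c$ produces a disk whose boundary is trivial in $F$. So $c$ is parallel to an annulus component $F_0$ of $F$, across a solid torus $U_0$ that is a component of $\Gamma^+$.

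Co-orient $F_0$ out of $U_0$. Its two boundary curves, oriented in parallel, have equal holonomy because they are homologous in $F_0$. They have opposite holonomy because they face each other across $c$. So their holonomy is zero. Hence $c$ contains a vertical annulus $A$, with short horizontal circles, that extends about $0.4n$ on each side of the middle of $c$.

By Theorem~\ref{Tdisk}, $U_0$ has a meridian disk $E_0$ with $|E_0\cap L|\le m$. The annulus $F_0$ has a spanning arc with $O(t)$ edges, and hence one of drift $O(t^2\epsilon n)$. Twisting this arc along a boundary curve of $F_0$, any number of times, adds only $O(t\epsilon n)$ to its drift, since that curve has zero holonomy. So after an isotopy near $\partial U_0$, the boundary of $E_0$ consists of a fiber of $c$ and an arc $\alpha\subset F_0$ of drift at most $n/100$. By a further isotopy supported in $M_0$, we may assume that $E_0$ contains the vertical band of width $n/3$ along $\alpha$.

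Remove from $E_0$ the strip between $\alpha$ and a lift of $\alpha$ in $S$ at distance about $n/4$. What remains is a monogon for $A$. Its vertical arc has length about $n/2$, and $A$ extends more than $n/10$ beyond each end. Since $n\ge k/\epsilon$, Proposition~\ref{Ptail} shows that $A$ meets $X$. But $c$ belongs to a component of $\Psi(K)$ that is not flat. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{general} and \ref{main}]
Suppose $M$ has no closed orientable incompressible surface of genus at least two. We may assume that $g/t$ is large enough for Proposition~\ref{Plink}. By Proposition~\ref{Pincomp}, $K$ is empty or a union of tori, so $\chi(K)=0$. Lemma~\ref{Lapprox}(4) gives $|\chi(S)|=O(ktn)$. Hence $g=O(kt^2n)=2^{O(t^2)}$ by Proposition~\ref{Plink}(3). The present value of $t$ is at most a constant times the original one, so Theorem~\ref{general} follows. Theorem~\ref{main} follows from it and \cite{CG}.
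\end{proof}

\begin{proof}[Proof of Corollary~\ref{stable}]
By Waldhausen's theorem \cite{W}, the corollary holds for $S^3$, and every splitting of an irreducible manifold is obtained by stabilizing an irreducible one. By Rubinstein and Scharlemann \cite{RS}, two irreducible splittings of a non-Haken manifold have a common stabilization whose genus is bounded by a linear function of their genera. Now apply Theorem~\ref{main}.
\end{proof}

\section{Examples of exponential genus}\label{Sexample}

We prove Theorem~\ref{lower} by Dehn filling a fixed link exterior so that it becomes an open book with a page of large genus. Strong irreducibility comes from the following theorem of Casson and Gordon, whose proof appears in the appendix of \cite{MSch}.

\begin{theorem}\label{TCG}
Let $\Sigma$ be a weakly reducible Heegaard surface of a closed orientable 3--manifold. Let $\kappa\subset\Sigma$ be a simple closed curve such that $\Sigma-\kappa$ is incompressible in both handlebodies. If $|j|\ge6$, then $\Sigma$ is a strongly irreducible Heegaard surface of the manifold obtained by $1/j$ surgery on $\kappa$, with the framing given by $\Sigma$.
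\end{theorem}

Let $Y$ be the exterior of the two-bridge link $6^2_2$, with boundary tori $T_1$ and $T_2$. This link consists of the closure of the braid $\sigma_1\sigma_2^{-1}$ and its axis; see \cite{Hir}. So $Y$ is hyperbolic and fibered, and the linking number is $\pm3$. Every closed incompressible surface in a two-bridge link exterior is $\partial$--parallel \cite{HT,FH}.

\begin{lemma}\label{Lfill}
There is a number $b$ such that, for all but finitely many slopes $r_1$ on $T_1$, the filling $Y(r_1,r_2)$ is hyperbolic and non-Haken for all but at most $b$ slopes $r_2$ on $T_2$.
\end{lemma}
\begin{proof}
By Thurston \cite{Th1}, the filling is hyperbolic once finitely many slopes on each torus are excluded. If it is also Haken, then $Y$ contains an incompressible and $\partial$--incompressible surface with nonempty boundary whose curves on $T_i$ have slope $r_i$. By Hatcher \cite{Hat}, the boundaries of such surfaces, suitably oriented and coherently so on each torus, lie in finitely many subspaces of $H_1(T_1;\mathbb R)\oplus H_1(T_2;\mathbb R)$ on which the intersection form vanishes. Each subspace has dimension at most two and meets each summand in at most a line. So the surfaces that meet only one torus give finitely many slopes. For surfaces that meet both tori, each subspace either allows only one slope $r_1$, or projects isomorphically to $H_1(T_1;\mathbb R)$, in which case $r_1$ determines $r_2$.
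\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
By \cite{Th2}, there is an open convex cone of fibered classes in $H^1(Y;\mathbb R)$ on which the Thurston norm is linear and positive. Choose a basis $e_0,e_1$ of $H^1(Y;\mathbb Z)$ in this cone, and put $e_{i+1}=e_i+e_{i-1}$. Any two consecutive classes form a basis, and the norms grow exponentially.

Let $p_i$ and $q_i$ be the values of $e_i$ on the two meridians. The fiber dual to $e_i$ is connected. It has $\gcd(p_i,3q_i)\le3$ boundary curves on $T_1$ and $\gcd(q_i,3p_i)$ on $T_2$. Since $q_i$ and $q_{i+1}$ are coprime, one of any two consecutive indices has $3\nmid q_i$. We consider only these indices. Let $r_i$ and $\lambda_i$ be the boundary slopes of the fiber on $T_1$ and $T_2$. Filling $T_1$ along $r_i$ gives a fibered manifold whose fiber $F_i$ has one boundary curve and genus exponential in $i$.

The slope $r_i$ is represented by the image of $e_i$ under a fixed injective homomorphism $H^1(Y;\mathbb Z)\to H_1(T_1;\mathbb Z)$. The automorphism $e_i\mapsto e_{i+1}$ permutes the finitely many lattices that contain the image with a given index. So a fixed power of it preserves $H_1(T_1;\mathbb Z)$ and acts on the Farey tessellation. It follows that $r_i$ is a vertex of a Farey triangle at distance $O(i)$ from a fixed triangle in the dual tree. The same holds for $\lambda_i$. Let $\mu_i$ be another vertex of such a triangle for $\lambda_i$, and put
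\[
M_{i,j}=Y(r_i,\ \mu_i+j\lambda_i).
\]
Fix a triangulation of $Y$ with one vertex on each boundary torus. Each step in the dual tree is realized by layering one tetrahedron on the boundary; see \cite{JS}. So $M_{i,j}$ has a triangulation with $O(i+|j|)$ tetrahedra.

The manifold $M_{i,j}$ is an open book with page $F_i$. Two pages form a Heegaard surface of genus $2\operatorname{genus}(F_i)$, and the complement of the binding in this surface is incompressible in both handlebodies. Passing from $j$ to $j'$ is a surgery on the binding with coefficient $\pm1/(j'-j)$. By Theorem~\ref{TCG}, the splitting is weakly reducible for at most six values of $j$.

The slopes $r_i$ are distinct. So for large $i$, Lemma~\ref{Lfill} gives some $j$ with $1\le j\le b+7$ for which $M_{i,j}$ is hyperbolic and non-Haken and the splitting is strongly irreducible. This manifold has $O(i)$ tetrahedra, and its volume is less than that of $Y$ by \cite{Th1}. Given a large $t$, take the largest admissible $i$ for which the bound on the number of tetrahedra is at most $t$.
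\end{proof}

\begin{thebibliography}{99}

\bibitem{BSS} D. Bachman, S. Schleimer and E. Sedgwick, \emph{Sweepouts of amalgamated 3--manifolds}. Algebr. Geom. Topol. \textbf{6} (2006), 171--194.

\bibitem{CG} A. Casson and C. Gordon, \emph{Reducing Heegaard splittings}. Topology Appl. \textbf{27} (1987), 275--283.

\bibitem{CoG} T. H. Colding and D. Gabai, \emph{Effective finiteness of irreducible Heegaard splittings of non-Haken 3--manifolds}. Duke Math. J. \textbf{167} (2018), 2793--2832.

\bibitem{CGK} T. H. Colding, D. Gabai and D. Ketover, \emph{On the classification of Heegaard splittings}. Duke Math. J. \textbf{167} (2018), 2833--2856.

\bibitem{FH} W. Floyd and A. Hatcher, \emph{The space of incompressible surfaces in a 2--bridge link complement}. Trans. Amer. Math. Soc. \textbf{305} (1988), 575--599.

\bibitem{FO} W. Floyd and U. Oertel, \emph{Incompressible surfaces via branched surfaces}. Topology \textbf{23} (1984), 117--125.

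\bibitem{HLP} J. Hass, J. Lagarias and N. Pippenger, \emph{The computational complexity of knot and link problems}. J. ACM \textbf{46} (1999), 185--211.

\bibitem{Hat} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}. Pacific J. Math. \textbf{99} (1982), 373--377.

\bibitem{HT} A. Hatcher and W. Thurston, \emph{Incompressible surfaces in 2--bridge knot complements}. Invent. Math. \textbf{79} (1985), 225--246.

\bibitem{Hir} E. Hironaka, \emph{Small dilatation mapping classes coming from the simplest hyperbolic braid}. Algebr. Geom. Topol. \textbf{10} (2010), 2041--2060.

\bibitem{JO} W. Jaco and U. Oertel, \emph{An algorithm to decide if a 3--manifold is a Haken manifold}. Topology \textbf{23} (1984), 195--209.

\bibitem{JS} W. Jaco and E. Sedgwick, \emph{Decision problems in the space of Dehn fillings}. Topology \textbf{42} (2003), 845--906.

\bibitem{Kal} T. Kalelkar, \emph{Strongly irreducible Heegaard splittings of hyperbolic 3--manifolds}. arXiv:1911.11964.

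\bibitem{L1} T. Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}. Invent. Math. \textbf{167} (2007), 135--177.

\bibitem{L2} T. Li, \emph{Heegaard surfaces and measured laminations, II: non-Haken 3--manifolds}. J. Amer. Math. Soc. \textbf{19} (2006), 625--657.

\bibitem{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3--manifolds}. Second edition, Springer, 2007.

\bibitem{MSS} Y. Moriah, S. Schleimer and E. Sedgwick, \emph{Heegaard splittings of the form $H+nK$}. Comm. Anal. Geom. \textbf{14} (2006), 215--247.

\bibitem{MSch} Y. Moriah and J. Schultens, \emph{Irreducible Heegaard splittings of Seifert fibered spaces are either vertical or horizontal}. Topology \textbf{37} (1998), 1089--1112.

\bibitem{R} J. H. Rubinstein, \emph{Polyhedral minimal surfaces, Heegaard splittings and decision problems for 3--dimensional manifolds}. Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 1--20.

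\bibitem{RS} J. H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3--manifolds}. Topology \textbf{35} (1996), 1005--1026.

\bibitem{S} M. Scharlemann, \emph{Local detection of strongly irreducible Heegaard splittings}. Topology Appl. \textbf{90} (1998), 135--147.

\bibitem{Sch} S. Schleimer, \emph{The disjoint curve property}. Geom. Topol. \textbf{8} (2004), 77--113.

\bibitem{St} M. Stocking, \emph{Almost normal surfaces in 3--manifolds}. Trans. Amer. Math. Soc. \textbf{352} (2000), 171--207.

\bibitem{Th1} W. Thurston, \emph{The geometry and topology of three-manifolds}. Lecture notes, Princeton University, 1979.

\bibitem{Th2} W. Thurston, \emph{A norm for the homology of 3--manifolds}. Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 99--130.

\bibitem{W} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3--Sph\"are}. Topology \textbf{7} (1968), 195--203.

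\end{thebibliography}
\end{document}
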